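\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,amsthm,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}

\begin{document}

\title{The gap distribution of the fractional parts of $\alpha p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Walker showed that, for almost every $\alpha$, the fractional parts of $\alpha p$ with $p$ prime do not have Poissonian pair correlation. We determine their local statistics, for almost every $\alpha$ and at every large height $x$. The gap distribution and all correlations of the points with $p\leq x$ are Poissonian once a very sparse set of heights is removed. At the removed heights, the exponential law of every mean in $[0,1)$ occurs as a limit. We also show that the fractional parts of $\alpha\lfloor m(\log m)^A\rfloor$ have Poissonian gaps and correlations for almost every $\alpha$ if and only if $A>1$.
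\end{abstract}

\maketitle

\section{Introduction}

Let $\cA$ be an infinite set of positive integers with $M=M(x)$ elements up to $x$, and let $\alpha$ be irrational. We study the points
\begin{equation}\label{eq:points}
\alpha n\in\T=\R/\Z,\qquad n\in\cA,\quad n\leq x,
\end{equation}
on the scale $1/M$. They cut $\T$ into $M$ arcs. Let $G(s;\alpha,x)$ be the proportion of these arcs which are longer than $s/M$. For $k\geq2$ and $F\in C_c(\R^{k-1})$, the $k$-level correlation is
\[
R_k(F;\alpha,x)=\frac1M\sum_{n_1,\dots,n_k}\ \sum_{m_2,\dots,m_k\in\Z}F\Big(\big(M(\alpha n_i-\alpha n_1+m_i)\big)_{2\leq i\leq k}\Big),
\]
where the $n_i$ are distinct elements of $\cA\cap[1,x]$. We call the points \emph{Poissonian}, as $x\to\infty$ through a given set, if $G(s;\alpha,x)\to e^{-s}$ for all $s>0$ and $R_k(F;\alpha,x)\to\int F$ for all $k$ and $F$. Independent uniform points behave in this way.

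Rudnick and Zaharescu \cite{RZ} proved that lacunary sequences are Poissonian for almost every $\alpha$. For sequences of polynomial growth, the metric theory has mostly been confined to $k=2$. Rudnick and Sarnak \cite{RS} treated the pair correlation of the $d$th powers, and there are general criteria in terms of additive energy \cite{ALL,BW}. For random sets the threshold lies near density $1/\log x$ \cite{BCGW}. Hauke \cite{Hauke} obtained Poissonian gaps for certain sequences of rough numbers when $\alpha$ is badly approximable, but such $\alpha$ form a null set.

For the primes, Walker \cite{Walker} proved that the pair correlation fails to be Poissonian for almost every $\alpha$. This leaves open what the local statistics of $\alpha p$ actually are. Our first theorem shows that the failure is confined to very few heights. We write $\log_j$ for the logarithm iterated $j$ times.

\begin{theorem}\label{thm:primes}
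Let $\cA$ be the set of primes. For almost every $\alpha$ the following hold.
\begin{enumerate}
\item There is a set $E_\alpha\subset[100,\infty)$ with
\[
\int_{E_\alpha\cap[100,Y]}\frac{dx}{x}\ll_\alpha \log_2Y\,(\log_3Y)^4
\]
such that the points \eqref{eq:points} are Poissonian as $x\to\infty$ outside $E_\alpha$.
\item For every $c\in[0,1]$ there is a sequence $x_i\to\infty$ such that $G(s;\alpha,x_i)\to e^{-s/c}$ for all $s>0$. When $c=0$ the limit is read as $0$.
\end{enumerate}
\end{theorem}

For slightly thinner sequences no heights have to be removed. As far as I know, the next theorem gives the first explicit integer sequences of polynomial growth whose gaps are Poissonian for almost every $\alpha$.

\begin{theorem}\label{thm:thin}
Let $A>0$ and $\cA=\{\lfloor m(\log m)^A\rfloor:m\geq3\}$. If $A>1$, then for almost every $\alpha$ the points \eqref{eq:points} are Poissonian as $x\to\infty$. If $A\leq1$, then for almost every $\alpha$ the function $G(s;\alpha,x)$ has no limit as $x\to\infty$, for any $s>0$.
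\end{theorem}

Both theorems come from one asymptotic formula, which is valid at all heights. From now on $\cA$ is one of the two sets above, and we put $A=1$ for the primes. A reduced fraction $a/q$ is \emph{admissible} for $(\alpha,x)$ if
\[
q\leq (xM)^{1/2},\qquad |q\alpha-a|\leq (xM)^{-1/2}.
\]
Such a fraction exists by Dirichlet's theorem. We write $\beta=\alpha-a/q$. For the primes, a residue $b$ modulo $q$ is \emph{allowed} if $(b,q)=1$. For the second sequence every residue is allowed. Let $\rho$ be the proportion of allowed residues. Let $\nu$ be the law on $\T$ of
\[
b/q+\beta y,
\]
where $b$ is a uniform allowed residue and $y$ is independent and uniform in $[0,x]$.

All intervals $I\subset\R$ below are fixed, bounded and of positive length. For $t\in\T$, let $N_I(t)$ be the number of points \eqref{eq:points} in $t+I/M$, and set
\[
\lambda_I(t)=M\nu(t+I/M).
\]

\begin{theorem}\label{thm:main}
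For almost every $\alpha$ the following holds. If $I_1,\dots,I_r$ are disjoint intervals and $k_1,\dots,k_r\geq0$ are integers, then as $x\to\infty$, for any choice of admissible fractions,
\[
\operatorname{meas}\{t\in\T:N_{I_i}(t)=k_i\text{ for all }i\leq r\}
=\int_\T\prod_{i\leq r}e^{-\lambda_{I_i}(t)}\frac{\lambda_{I_i}(t)^{k_i}}{k_i!}\,dt+o(1).
\]
\end{theorem}

Thus the points $\alpha p$ look locally like independent samples from the measure $\nu$ suggested by the major arc approximation, although $q$ may be as large as $x/\sqrt{\log x}$. The shape of $\nu$ on the scale $1/M$ is governed by
\[
K=\rho D,\qquad\text{where}\quad D=\max\big(q/M,\ x|q\alpha-a|\big)\leq (x/M)^{1/2}.
\]
We shall see that the statistics are Poissonian when $K\to\infty$ and degenerate when $K\to0$.

The proof uses moments, as in Gallagher's deduction \cite{Gallagher} of Poisson statistics for the primes from the prime tuples conjecture. The differences of primes that matter here lie in a Bohr set with only $(\log x)^{O(1)}$ elements. As in the three gap theorem, these are small integer combinations of two Farey denominators of $\alpha$. When $\alpha$ varies, the two denominators behave as free variables. The tuples we need then form systems of finite complexity in the sense of Green and Tao \cite{GT}. A theorem of Leng \cite{Leng} counts them with an error small enough for the Borel--Cantelli lemma. The use of unusually good rational approximations to produce exceptional heights goes back to Walker \cite{Walker}.

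We pass from $\cA$ to $\nu$ through a model which keeps only the small primes. Let $X$ be the power of $2$ with $X/2<x\leq X$, and put
\[
L=\log X,\qquad \delta=L^{-A},\qquad Q=\exp(L^{1/10}).
\]
Then $M\sim\delta x$. Let $P=\prod_{p<Q}p$ for the primes, and $P=1$ for the second sequence. Put $V=\varphi(P)/P$. By Mertens' theorem, in both cases
\begin{equation}\label{eq:V}
\delta^{1/2}/V\to0.
\end{equation}
Define
\[
w(n)=\frac{\delta}{V}1_{(n,P)=1}\quad(n\in\Z),\qquad
W_I(t)=\sum_{\substack{1\leq n\leq x\\ \alpha n\in t+I/M}}w(n).
\]
The main work is in three propositions. In each of them $x\to\infty$ along a sequence, and an admissible fraction has been chosen for each $x$.

\begin{prop}\label{prop:moments}
Let $\alpha$ be irrational and suppose that $K\geq c>0$. There is $C=C(c,I)$ such that for every integer $j\geq1$
\[
\limsup\int_\T W_I(t)^j\,dt\leq (Cj)^j.
\]
\end{prop}

\begin{prop}\label{prop:model}
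For every irrational $\alpha$,
\[
\int_\T|W_I(t)-\lambda_I(t)|\,dt\to0.
\]
\end{prop}

\begin{prop}\label{prop:compare}
For almost every $\alpha$ the following holds whenever $K\geq c>0$. Let $I_1,\dots,I_j$ be any intervals. Let $T(t)$ count the tuples of distinct $n_1,\dots,n_j\in\cA\cap[1,x]$ with $\alpha n_i\in t+I_i/M$ for all $i$. Then
\[
\int_\T T(t)\,dt=\int_\T\prod_{i\leq j}W_{I_i}(t)\,dt+o(1).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\alpha$ as in Proposition \ref{prop:compare}. It suffices to show that every sequence $x\to\infty$ has a subsequence along which the formula holds. We may therefore assume that either $K\to0$ or $K\geq c>0$.

Suppose that $K\to0$. The support of $\nu$ is a union of $\rho q\leq KM$ arcs of total length at most $\rho q|\beta|x\leq K$. It contains all the points \eqref{eq:points}, except for $O(L)$ points coming from primes dividing $q$. Hence all the $N_{I_i}(t)$ and $\lambda_{I_i}(t)$ vanish outside a set of measure $O(K+L/M)$, and the formula follows.

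Suppose that $K\geq c$, and regard $t$ as a uniform random point of $\T$. By Proposition \ref{prop:moments}, along a subsequence the vector $(W_{I_i})_i$ converges in law, and with all its moments, to a vector $(\xi_i)_i$ with $\E\xi_i^j\leq(Cj)^j$. Given $(\xi_i)_i$, let $Z_1,\dots,Z_r$ be independent Poisson variables with means $\xi_i$.

Apply Proposition \ref{prop:compare} with each interval repeated any number of times. Since the $I_i$ are disjoint, it shows that the joint factorial moments of $(N_{I_i})_i$ converge to the joint moments of $(\xi_i)_i$. These are the joint factorial moments of $(Z_i)_i$. For small $\eta>0$ we have
\[
\E(1+\eta)^{Z_1+\dots+Z_r}=\E e^{\eta(\xi_1+\dots+\xi_r)}<\infty,
\]
so $(Z_i)_i$ is determined by its moments. Thus $(N_{I_i})_i\to(Z_i)_i$ in law. By Proposition \ref{prop:model}, $(\lambda_{I_i})_i\to(\xi_i)_i$ in law. Both sides of the formula therefore tend to the probability that $Z_i=k_i$ for all $i$.
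\end{proof}

\begin{rmk}
The argument does not identify any individual $\alpha$ for which the theorems hold. Leng's theorem is needed only for the primes, and Theorem \ref{thm:thin} does not depend on it.
\end{rmk}

Section \ref{sec:prelim} collects the facts we need about Gowers norms and sieves. The next three sections prove the propositions in order, and the last section deduces Theorems \ref{thm:primes} and \ref{thm:thin}. Implied constants may depend on $A$ and on other fixed parameters. We write $e(y)=e^{2\pi iy}$, and $\|y\|$ for the distance from $y$ to $\Z$.

\section{Preliminary Results}\label{sec:prelim}

For a finitely supported function $F$ on $\Z$ and $s\geq2$, we normalise the Gowers norm by
\[
\|F\|_{U^s}^{2^s}=\frac1{X^{s+1}}\sum_{n,d_1,\dots,d_s\in\Z}\ \prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(n+\omega\cdot d),
\]
where $\mathcal C$ is complex conjugation. This is a norm, and it is invariant under translation and under multiplication by linear phases. If $F$ is bounded and supported in $[1,2X]$, then trivially
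\begin{equation}\label{eq:trivial}
\|F\|_{U^s}^{2^s}\ll\frac1X\sum_n|F(n)|.
\end{equation}

Our one deep input is due to Leng \cite{Leng}. It rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}, and it sharpens a bound of Tao and Ter\"av\"ainen \cite{TT}.

\begin{theorem}[Leng]\label{thm:leng}
Let $P=\prod_{p<Q}p$ with $Q=\exp((\log X)^{1/10})$. For all $s\geq2$ and $B>0$,
\[
\Big\|\Big(\Lambda-\frac{P}{\varphi(P)}1_{(\cdot,P)=1}\Big)1_{[1,X]}\Big\|_{U^s}\ll_{s,B}(\log X)^{-B}.
\]
\end{theorem}

The next lemma gives a common form of this estimate for our two sequences. Put $X_0=Xe^{-\sqrt L}$.

\begin{lemma}\label{lem:uniform}
For large $X$ there is a function $f:\Z\to[0,2]$, supported on $\cA\cap[1,X]$, such that $f=1+o(1)$ uniformly on $\cA\cap(X_0,X]$ and
\[
\|f-w1_{[1,X]}\|_{U^s}\ll_{s,B}L^{-B}\qquad\text{for all }s\geq2,\ B>0.
\]
\end{lemma}

\begin{proof}
For the primes take $f(p)=(\log p)/L$. The bound follows from Theorem \ref{thm:leng}, after using \eqref{eq:trivial} to remove the higher prime powers.

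For the second sequence, let $g$ be the inverse of the function $y(\log y)^A$, and write $\ell=\log g(y)$. Differentiation gives $g^{(k)}(y)=g(y)^{1-k}S_k(\ell)$, where
\[
S_1=(\ell^A+A\ell^{A-1})^{-1},\qquad S_{k+1}=S_1\big(S_k'-(k-1)S_k\big).
\]
By induction each $S_k$ is a power of $\ell$ times a function analytic in $1/\ell$, and
\[
S_k(\ell)\sim(-1)^{k-1}A\,(k-2)!\,\ell^{-kA-1}\qquad(k\geq2).
\]
Hence, for each $k\geq2$, the derivative $g^{(k)}$ has constant sign on $[X_0,2X]$ and satisfies there
\begin{equation}\label{eq:deriv}
|g^{(k)}(y)|=X^{1-k+o(1)}.
\end{equation}
Also $\gamma(n)=g(n+1)-g(n)$ is decreasing on $(X_0,X]$, and equals $(1+o(1))\delta$ there.

Set $f=\delta1_{\cA}/\gamma$ on $(X_0,X]$, and $f=0$ elsewhere. Let $\psi(y)=\{y\}-\frac12$. Since $1_\cA(n)=\lceil g(n+1)\rceil-\lceil g(n)\rceil$, we have on $(X_0,X]$
\[
f(n)-w(n)=\frac{\delta}{\gamma(n)}\big(\psi(-g(n+1))-\psi(-g(n))\big).
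\]
The integers $n\leq X_0$ are negligible by \eqref{eq:trivial}, and the monotone factor $\delta/\gamma$ is removed by partial summation. So it is enough to bound $\|\psi(-g)1_\cJ\|_{U^s}$ uniformly for intervals $\cJ\subset(X_0,2X]$.

Let $H=e^{\sqrt L}$ and $1\leq|h|\leq H$. By \eqref{eq:deriv} and van der Corput's second derivative test \cite{GK},
\begin{equation}\label{eq:vdc}
\sum_{n\in\cJ}e(hg(n))\ll X^{1/2+o(1)}.
\end{equation}
Now consider the sum defining $\|e(hg)1_\cJ\|_{U^s}^{2^s}$. The terms with some $|d_i|<X_0$ contribute $O(e^{-\sqrt L})$. For every other $d$, the variable $n$ runs over an interval and the phase is an $s$-fold difference of $hg$. Up to sign, its second derivative is the integral of $hg^{(s+2)}$ over a box with sides $|d_i|$, and so has size $X^{-1+o(1)}$. The sum over $n$ is again $O(X^{1/2+o(1)})$. Therefore
\begin{equation}\label{eq:phase}
\|e(hg)1_\cJ\|_{U^s}^{2^s}\ll e^{-\sqrt L}.
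\end{equation}
By Vaaler's theorem \cite[Appendix]{GK}, there are $c_h\ll1/|h|$ and $b_h\ll1/H$ with
\[
\Big|\psi(y)-\sum_{1\leq|h|\leq H}c_he(hy)\Big|\leq\sum_{|h|\leq H}b_he(hy).
\]
We use \eqref{eq:phase} for the trigonometric polynomial, and \eqref{eq:trivial} with \eqref{eq:vdc} for the remainder. This gives $\|\psi(-g)1_\cJ\|_{U^s}\ll\sqrt L\exp(-2^{-s}\sqrt L)$, which suffices.
\end{proof}

Gowers norms enter through a form of the generalised von Neumann inequality \cite{GT}. Here $U^j(\Z_N)$ is the usual Gowers norm on $\Z_N=\Z/N\Z$.

\begin{lemma}\label{lem:vn}
Let $N$ be prime, and let $(u_1,v_1),\dots,(u_j,v_j)\in\Z_N^2$ be distinct. If $\sigma$ and $F_1,\dots,F_j$ are bounded by $1$, then
\[
\Big|\E_{n,r,r'\in\Z_N}\,\sigma(r,r')\prod_{i\leq j}F_i(n+u_ir+v_ir')\Big|\leq\min_i\|F_i\|_{U^j(\Z_N)}.
\]
\end{lemma}

\begin{proof}
By symmetry it suffices to obtain the bound $\|F_1\|_{U^j(\Z_N)}$. Write $\ell_i(z)$ for the $i$th linear form, with $z=(n,r,r')$. No two of these forms are proportional. So for each $i\geq2$ there is $z_i$ with $\ell_i(z_i)=0$ and $\ell_1(z_i)=1$. Put $z_1=(1,0,0)$.

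Replace $z$ by $z+\sum_i y_iz_i$ and average over $y\in\Z_N^j$. The first function becomes $F_1(\ell_1(z)+y_1+\dots+y_j)$. The factor $\sigma$ does not depend on $y_1$, and for $i\geq2$ the factor $F_i$ does not depend on $y_i$. For each fixed $z$, we now obtain the bound by $j$ applications of the Cauchy--Schwarz inequality.
\end{proof}

From here on, $\E$ applied to a periodic function of $n$ denotes its mean over a period.

\begin{lemma}\label{lem:fund}
Fix $j$. Let $F(n)=\prod_{i\leq j}1_{(n+h_i,d_i)=1}$, where the $h_i$ are integers and the $d_i$ divide $P$. For any interval $\cJ$ of length at most $X$,
\[
\sum_{n\in\cJ}F(n)=|\cJ|\,\E F+O_j(Xe^{-\sqrt L}).
\]
\end{lemma}

\begin{proof}
At most $j$ classes are removed modulo each prime $p<Q$. If every class is removed for some prime, then $F=0$. Otherwise apply the fundamental lemma of the sieve \cite[Chapter 6]{IK} in dimension $j$ and with level $X^{1/2}$. Its error is $O_j(X\exp(-L^{9/10}/2)+X^{2/3})$.
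\end{proof}

\begin{lemma}\label{lem:residues}
Let $d,h\geq1$ be integers and $\mu=h\varphi(d)/d$. Let $Y(n)$ be the number of integers among $n+1,\dots,n+h$ which are coprime to $d$. Then
\[
\E(Y-\mu)^2\leq\mu,\qquad (\E Y^j)^{1/j}\leq C_0\mu+j\quad(j\geq1),
\]
where $C_0$ is absolute.
\end{lemma}

\begin{proof}
The variance bound is due to Hausman and Shapiro \cite{HS}. For the second bound, fix $n$ modulo the primes $p\mid d$ with $p\leq h$. By the upper bound sieve \cite[Chapter 3]{MV}, at most
\[
C_0h\prod_{p\mid d,\ p\leq h}(1-1/p)
\]
of the $h$ integers are free of these primes. Any $j$ of them are distinct modulo each prime $p>h$. They are therefore all coprime to such a $p$ with probability $1-j/p\leq(1-1/p)^j$. It follows that
\[
\E\,Y(Y-1)\cdots(Y-j+1)\leq(C_0\mu)^j.
\]
The product on the left is at least $\max(Y-j,0)^j$, so Minkowski's inequality finishes the proof.
\end{proof}

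In the next two sections we write
\[
P_1=(P,q),\qquad P_2=P/P_1,\qquad V_i=\varphi(P_i)/P_i.
\]
Then $V=V_1V_2$ and $V_1\geq\rho$. Moreover $a$ is invertible modulo $P_1$, and $q$ is invertible modulo $P_2$.

\section{Proof of Proposition \ref{prop:moments}}

For $i=1,2$ define
\[
\cH_i=\{h\in\Z:|h|\leq iX,\ \|\alpha h\|\leq i|I|/M\},\qquad \Sigma_i(n)=\sum_{h\in\cH_i}w(n+h).
\]
We first cover $\cH_2$ by progressions of difference $q$. Given $h\in\cH_2$, let $m$ be the integer nearest to $\alpha h$, and put
\[
b=ah-qm=q(\alpha h-m)-(q\alpha-a)h.
\]
Then $|b|\ll D$. Since $D\geq K\geq c$, the integer $b$ lies in a range of $O(D)$ consecutive integers. For fixed $b$, the possible pairs $(h,m)$ differ by multiples of $(q,a)$. So the corresponding $h$ lie in a progression of difference $q$ and length
\[
\ll1+\min\Big(\frac xq,\frac1{M|q\alpha-a|}\Big)=1+\frac{x}{MD}\ll\frac1{\delta D}.
\]
In particular $|\cH_2|\ll1/\delta$.

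On the progression belonging to $b$ we have $ah\equiv b\pmod q$. Thus $(n+h,P_1)=1$ if and only if $(an+b,P_1)=1$. Consequently
\[
\Sigma_2(n)\leq\frac\delta V\sum_b1_{(an+b,P_1)=1}\,Y_b(n),
\]
where $Y_b(n)$ counts the $h$ in that progression with $(n+h,P_2)=1$.

The residues of $n$ modulo $P_1$ and $P_2$ are independent. Fix the first, and apply Minkowski's inequality and Lemma \ref{lem:residues} to the $Y_b$. Then apply Lemma \ref{lem:residues} to the number of $b$ which contribute. This gives
\[
(\E\Sigma_2^j)^{1/j}\leq\frac\delta V\,(C_1DV_1+j)\Big(\frac{C_1V_2}{\delta D}+j\Big),
\]
with $C_1=C_1(c,I)$. Here $DV_1\geq K\geq c$. Also $V_2/(\delta D)\gg V\delta^{-1/2}$, which tends to infinity by \eqref{eq:V}. Hence, for each fixed $j$ and all large $x$,
\begin{equation}\label{eq:sigma}
\E\Sigma_2^j\leq(Cj)^j,\qquad C=C(c,I).
\end{equation}

Now expand $W_I^j$ and integrate. A tuple $(n_1,\dots,n_j)$ contributes only if every $n_i-n_1$ lies in $\cH_1$, and it does so on a set of $t$ of measure at most $|I|/M$. There are $L^{O(1)}$ tuples of differences, so Lemma \ref{lem:fund} gives
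\[
\int_\T W_I^j\,dt\leq\frac{|I|}{M}\sum_{n\leq x}w(n)\Sigma_1(n)^{j-1}
=\frac{|I|x}{M}\,\E\big(w\Sigma_1^{j-1}\big)+o(1).
\]
For $h\in\cH_1$ we have $h+\cH_1\subset\cH_2$. By translation invariance,
\[
|\cH_1|\,\E\big(w\Sigma_1^{j-1}\big)=\E\sum_{h\in\cH_1}w(n+h)\Sigma_1(n+h)^{j-1}\leq\E\Sigma_2^j.
\]
Finally, some arc of length $|I|/M$ contains at least $|I|X/M$ of the points $\alpha n$ with $1\leq n\leq X$. Taking differences shows that $|\cH_1|\geq|I|X/M$. Thus $\int W_I^j\,dt\leq\E\Sigma_2^j+o(1)$, and the proposition follows from \eqref{eq:sigma}. \qed

\section{Proof of Proposition \ref{prop:model}}

For a function $F\geq0$ on $\Z$, let $[F]$ be the measure on $\T$ with mass $F(n)$ at $\alpha n$ for each $1\leq n\leq x$. For measures $\mu,\mu'$ of total mass $O(M)$, write $\mu\approx\mu'$ if
\[
\int_\T|\mu(t+I/M)-\mu'(t+I/M)|\,dt\to0.
\]
We must show that $[w]\approx M\nu$. By Fubini's theorem, the relation $\approx$ is preserved by a change of total variation $o(M)$. It is also preserved by moving every point a distance which is uniformly $o(1/M)$.

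Put $J=\lfloor V^{-1/2}\delta^{-1/4}\rfloor$. By \eqref{eq:V} we have $JV\to\infty$ and $J\delta^{1/2}\to0$. Since $a/q$ is admissible,
\begin{equation}\label{eq:J}
Jq=o(x),\qquad J|q\alpha-a|=o(1/M).
\end{equation}
Let $1\leq u\leq J$. The measure $[w(\cdot+uq)]$ is obtained from $[w]$ by shifting the range of $n$ by $uq$, and then rotating by $-u(q\alpha-a)$. By Lemma \ref{lem:fund} and \eqref{eq:J}, the first step is a change of total variation $o(M)$. The rotation is through $o(1/M)$. Both estimates are uniform in $u$, so
\[
[w]\approx[\bar w],\qquad\text{where}\quad \bar w(n)=\frac1J\sum_{u\leq J}w(n+uq).
\]

Let $w_1(n)=\delta V_1^{-1}1_{(n,P_1)=1}$. Then $\bar w=w_1Y/(JV_2)$, where $Y(n)$ counts the $u\leq J$ with $(n+uq,P_2)=1$. The functions $w_1$ and $Y$ are independent, so Lemma \ref{lem:residues} gives
\[
\E(\bar w-w_1)^2\leq\frac{\delta^2}{V_1}\cdot\frac1{JV_2}=\frac{\delta^2}{JV}=o(\delta^2).
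\]
After expanding the square, Lemma \ref{lem:fund} turns this into $\sum_{n\leq x}(\bar w-w_1)^2=o(\delta^2x)$. By the Cauchy--Schwarz inequality, $\sum_{n\leq x}|\bar w-w_1|=o(M)$. Hence $[\bar w]\approx[w_1]$.

Let $w_2$ equal $\delta/\rho$ on the allowed residues modulo $q$, and vanish elsewhere. For the second sequence $w_2=w_1$. For the primes, both functions have period $q\leq x$, and
\[
\E|w_1-w_2|=2\delta\Big(1-\prod_{p\mid q,\ p\geq Q}\Big(1-\frac1p\Big)\Big)\ll\frac{\delta L}{Q}.
\]
So $[w_1]\approx[w_2]$ in both cases.

Put $x'=q\lfloor x/q\rfloor$ and discard the integers in $(x',x]$. They carry mass at most $\delta q=o(M)$. If $uq<n\leq(u+1)q\leq x'$, spread the mass at $\alpha n=an/q+\beta n$ uniformly over the points
\[
an/q+\beta y,\qquad uq\leq y\leq(u+1)q.
\]
No mass moves further than $|\beta|q=o(1/M)$. Multiplication by $a$ permutes the allowed residues. The resulting measure is therefore $\delta x'$ times the law of $b/q+\beta y$, with $b$ a uniform allowed residue and $y$ uniform in $[0,x']$. Since $x'\sim x$ and $\delta x\sim M$, it differs from $M\nu$ by $o(M)$ in total variation. \qed

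\section{Proof of Proposition \ref{prop:compare}}

Take $f$ from Lemma \ref{lem:uniform}, and write $f_x=f1_{[1,x]}$ and $w_x=w1_{[1,x]}$. Let
\[
\cB=\{h\in\Z:|h|\leq X,\ \|\alpha h\|\leq L^{A+1}/X\}.
\]
For the primes, the following lemma says that the Hardy--Littlewood formula holds for \emph{every} tuple from $\cB$.

\begin{lemma}\label{lem:bohr}
For almost every $\alpha$ the following holds. Let $j$ and $B$ be positive integers, and let $X$ be a sufficiently large power of $2$. Then $|\cB|\ll L^{2A+4}$. Moreover, for all $x\leq X$ and all distinct $h_1,\dots,h_j\in\cB$,
\[
\Big|\sum_n\prod_{i\leq j}f_x(n+h_i)-\sum_n\prod_{i\leq j}w_x(n+h_i)\Big|\leq XL^{-B}.
\]
\end{lemma}

\begin{proof}
Fix $j$ and $B$. We show that, for a given $X$, the conclusion fails on a set of $\alpha\in[0,1]$ of measure $O(L^{-2})$. This is summable over powers of $2$, so the lemma will follow from the Borel--Cantelli lemma. Since $f$ and $w$ are bounded, it is enough to obtain the bound $\frac12XL^{-B}$ when $x$ is a multiple of $XL^{-B-1}$.

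Let $b/r<\alpha<b'/r'$ be the neighbours of $\alpha$ among the Farey fractions of order $X$. Then $b'r-br'=1$ and $r+r'>X$. The ordered pair $(r,r')$ determines the Farey interval, whose length is $1/(rr')$. The set of $\alpha$ with $\min(r,r')<X/L^2$ therefore has measure at most
\[
2\sum_{r<X/L^2}\ \sum_{X-r<r'\leq X}\frac1{rr'}\ll L^{-2}.
\]
We discard this set. Each remaining pair $(r,r')$ corresponds to an interval of length at most $L^4/X^2$.

Let $h\in\cB$, and let $m$ be the integer nearest to $\alpha h$. Then
\[
h=ur+vr',\qquad u=hb'-mr',\quad v=mr-hb.
\]
Now $|b'-\alpha r'|\leq1/r$, so
\[
|u|=|h(b'-\alpha r')+r'(\alpha h-m)|\leq L^2+L^{A+1}\leq U,\qquad U:=2L^{A+2}.
\]
In the same way $|v|\leq U$. This proves the bound for $|\cB|$.

Fix one of the chosen values of $x$, and fix distinct integer pairs $(u_i,v_i)\in[-U,U]^2$ for $i\leq j$. There are $L^{O(1)}$ such choices. For all integers $1\leq r,r'\leq X$ put
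\[
\Delta(r,r')=\sum_n\Big(\prod_{i\leq j}f_x(n+u_ir+v_ir')-\prod_{i\leq j}w_x(n+u_ir+v_ir')\Big).
\]
Choose a prime $N$ with $10UX<N\leq20UX$, and regard $f_x$ and $w_x$ as functions on $\Z_N$. They are supported in $[1,X]$ and the shifts have size at most $2UX$. So $\Delta$ is unchanged if $n$ is summed over $\Z_N$.

Write the difference of products as a telescoping sum of $j$ products, each with a factor $f_x-w_x$. Apply Lemma \ref{lem:vn}, taking $\sigma$ to be the sign of $\Delta$ on $[1,X]^2$ and zero elsewhere. By monotonicity of the Gowers norms,
\[
\sum_{r,r'\leq X}|\Delta(r,r')|\ll N^3\|f_x-w_x\|_{U^{j+1}(\Z_N)}.
\]
The Fourier coefficients of $1_{[1,x]}$ on $\Z_N$ have absolute sum $O(L)$. For functions supported in $[1,X]$, the $U^{j+1}(\Z_N)$ norm is at most the $U^{j+1}$ norm of Section \ref{sec:prelim}. Lemma \ref{lem:uniform} therefore gives, for every $B'$,
\[
\sum_{r,r'\leq X}|\Delta(r,r')|\ll N^3L\,\|f-w1_{[1,X]}\|_{U^{j+1}}\ll X^3L^{-B'}.
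\]
Hence $|\Delta(r,r')|>\frac12XL^{-B}$ for only $O(X^2L^{B-B'})$ pairs. The corresponding $\alpha$ that we have not discarded have measure $O(L^{4+B-B'})$. We sum over the $L^{O(1)}$ choices and take $B'$ large. Distinct $h_i\in\cB$ give distinct pairs $(u_i,v_i)$, so this proves the lemma.
\end{proof}

We now prove the proposition for any irrational $\alpha$ satisfying Lemma \ref{lem:bohr}. For a function $F$ supported in $[1,x]$, put
\[
\mathcal T(F)=\int_\T\ \sum_{n_1,\dots,n_j\text{ distinct}}\ \prod_{i\leq j}F(n_i)1_{\alpha n_i\in t+I_i/M}\,dt.
\]
Writing $n_i=n+h_i$ with $h_1=0$, we get
\[
\mathcal T(F)=\sum_{\substack{h_1,\dots,h_j\text{ distinct}\\ h_1=0}}\Psi(h)\sum_n\prod_{i\leq j}F(n+h_i),
\qquad \Psi(h)=\operatorname{meas}\bigcap_{i\leq j}(\alpha h_i-I_i/M).
\]
Here $\Psi(h)\ll1/M$. For large $X$, a term is nonzero only if every $h_i$ lies in $\cB$. Lemma \ref{lem:bohr}, with $B$ large, thus gives
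\[
\mathcal T(f_x)=\mathcal T(w_x)+o(1).
\]

Let $I$ be an interval containing all the $I_i$. If we drop the condition that the $n_i$ be distinct in $\mathcal T(w_x)$, we add at most
\[
j^2\,\frac\delta V\int_\T W_I^{j-1}\,dt.
\]
This is $o(1)$ by \eqref{eq:V} and Proposition \ref{prop:moments}. Therefore
\[
\mathcal T(f_x)=\int_\T\prod_{i\leq j}W_{I_i}\,dt+o(1),
\]
and the right side is bounded, again by Proposition \ref{prop:moments}.

It remains to replace $f_x$ by $1_{\cA\cap[1,x]}$. For either function, the tuples with some $n_i\leq X_0$ contribute $O(X_0|\cB|^{j-1}/M)=o(1)$. On all other tuples from $\cA\cap[1,x]$ we have $\prod_i f(n_i)=1+o(1)$ uniformly. Every term is nonnegative, so $\int T\,dt=\mathcal T(f_x)+o(1)$, as required. \qed

\section{Proofs of Theorems \ref{thm:primes} and \ref{thm:thin}}

Throughout this section $\alpha$ satisfies Proposition \ref{prop:compare}, and hence Theorem \ref{thm:main}. If the gaps between the points \eqref{eq:points} have lengths $g_1/M,\dots,g_M/M$, then
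\begin{equation}\label{eq:hole}
\operatorname{meas}\{t:N_{(0,s]}(t)=0\}=\frac1M\sum_{i\leq M}\max(g_i-s,0)=\int_s^\infty G(u;\alpha,x)\,du.
\end{equation}
The function $G$ is monotone in $u$. So if \eqref{eq:hole} converges for all $s>0$ to a differentiable function $\Phi(s)$, then $G(s;\alpha,x)\to-\Phi'(s)$.

\begin{lemma}\label{lem:poisson}
The points \eqref{eq:points} are Poissonian along any sequence with $K\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:residues}, the number of integers in allowed classes in a randomly placed real interval of length $h$ differs from $\rho h$ by $O(1+\sqrt{\rho h})$ in $L^2$. We use this to show that $\lambda_I\to|I|$ in $L^1(\T)$.

Suppose first that $D=q/M$. Then $\lambda_I(t)$ is the average over $y\in[0,x]$ of
\[
K^{-1}\#\{b\text{ allowed}:b/q\in t-\beta y+I/M\}.
\]
Taking $h=|I|q/M$, we see that each of these functions is $|I|+O(K^{-1/2})$ in $L^2$. Suppose next that $D=x|q\alpha-a|$. Then $\nu$ has density
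\[
K^{-1}\#\{b\in\Z\text{ in an allowed class}:t-b/q\in\beta[0,x]\}.
\]
Taking $h=D$, we see that this is $1+O(K^{-1/2})$ in $L^2$. The claim follows in both cases.

Theorem \ref{thm:main} now shows that \eqref{eq:hole} tends to $e^{-s}$, so $G(s;\alpha,x)\to e^{-s}$.

For the correlations, place a unit mass at each point $(M(\alpha n_i-t+m_i))_{i\leq k}\in\R^k$, where the $n_i\in\cA\cap[1,x]$ are distinct and $m_i\in\Z$. Let $\mu_k$ be the average of this measure over $t\in[0,1]$. By Propositions \ref{prop:moments} and \ref{prop:model}, $W_I\to|I|$ in $L^j$ for every finite $j$. So Proposition \ref{prop:compare} gives
\[
\mu_k(I_1\times\dots\times I_k)\to|I_1|\cdots|I_k|.
\]
Thus $\mu_k$ converges vaguely to Lebesgue measure. Take $\phi\in C_c(\R)$ with $\int\phi=1$. The integral of $\phi(y_1)F(y_2-y_1,\dots,y_k-y_1)$ against $\mu_k$ is exactly $R_k(F;\alpha,x)$, which therefore tends to $\int F$.
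\end{proof}

\begin{lemma}\label{lem:exceptional}
Suppose that $A\leq1$; this includes the primes. For almost every $\alpha$ and every $c\in[0,1)$, there is a sequence $x_i\to\infty$ with $G(s;\alpha,x_i)\to e^{-s/c}$ for all $s>0$.
\end{lemma}

\begin{proof}
Let $c'\in(0,1)$ be rational. The integers $q$ with $\varphi(q)/q\geq c'$ have positive lower density, so the sum of $1/(q\log q\log_2q)$ over them diverges. The classical theorem of Duffin and Schaeffer \cite{DS} applies to any divergent approximation function supported where $\varphi(q)/q$ is bounded below. It shows that almost every $\alpha$ has, for each such $c'$, infinitely many reduced approximations with
\[
\frac{\varphi(q)}q\geq c',\qquad |q\alpha-a|\leq\frac1{q\log q\log_2q}.
\]

Let $0<c<1$. Choose $c'>c$, and for these fractions put $x=c/(\rho|q\alpha-a|)$. Then $x\geq cq\log q\log_2q$. Since $M\gg x/\log x$, we have $q=o(M)$. Also $x|q\alpha-a|\leq1$, so $a/q$ is admissible for large $q$.

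The $\rho q$ arcs which support $\nu$ have length $c/(\rho q)\leq1/q$, so their interiors are disjoint. Thus $\nu$ has density $1/c$ on a union of $o(M)$ arcs of total length $c$. By Theorem \ref{thm:main}, the quantity \eqref{eq:hole} tends to $1-c+ce^{-s/c}$. Hence $G(s;\alpha,x)\to e^{-s/c}$.

The case $c=0$ follows by letting $c\to0$ and taking a diagonal sequence, using the monotonicity of $G$ in $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
Let $E_\alpha$ be the set of $x\geq100$ for which some admissible fraction has $K\leq\log_3x$. Such a fraction satisfies
\[
\varphi(q)\leq M\log_3x,\qquad \Big|\alpha-\frac aq\Big|\leq\frac{\log_3x}{x\varphi(q)}.
\]
The standard bound $\sum_{q\leq z}(q/\varphi(q))^2\ll z$ and a dyadic decomposition show that there are $O(y)$ integers with $\varphi(q)\leq y$. Hence
\[
\operatorname{meas}\{\alpha\in[0,1]:x\in E_\alpha\}\ll\frac{M(\log_3x)^2}{x}\ll\frac{(\log_3x)^2}{\log x}.
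\]
By Fubini's theorem,
\[
\int_0^1\int_{E_\alpha}\frac{dx}{x\log_2x\,(\log_3x)^4}\,d\alpha
\ll\int_{100}^\infty\frac{dx}{x\log x\log_2x\,(\log_3x)^2}<\infty.
\]
So the inner integral is finite for almost every $\alpha$, which gives the stated bound for $E_\alpha$. Outside $E_\alpha$ we have $K\to\infty$, and Lemma \ref{lem:poisson} proves part (1). Part (2) follows from part (1) when $c=1$, and from Lemma \ref{lem:exceptional} when $c<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Let $A>1$. By the Borel--Cantelli lemma, almost every $\alpha$ satisfies $q\|q\alpha\|\gg_\alpha(\log2q)^{-(1+A)/2}$ for all $q\geq1$. Here $\rho=1$, so every admissible fraction has
\[
K^2\geq\frac qM\cdot x|q\alpha-a|\gg_\alpha(\log x)^{(A-1)/2}.
\]
Thus $K\to\infty$ as $x\to\infty$, and Lemma \ref{lem:poisson} applies. If $A\leq1$, Lemma \ref{lem:exceptional} with $c=0$ and $c=\frac12$ gives two different subsequential limits of $G(s;\alpha,x)$ for every $s>0$.
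\end{proof}

\end{document}
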